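# Generic regularity of nonlocal minimal surfaces: two extra dimensions for every $s$, and dimension eleven for $s$ near $1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n_s^*$ be the largest dimension in which all minimizing cones for the $s$-perimeter are flat. We prove that, for every $s\in(0,1)$, minimizers with generic exterior data are smooth up to dimension $n_s^*+2$. For $s$ close to $1$ they are generically smooth up to dimension $11$. The previously known ranges were $n_s^*+1$ and $8$. In higher dimensions we improve the bound on the dimension of the generic singular set. The exterior datum is arbitrary, and it suffices to perturb it inside any prescribed ball.

## 1. Introduction

Let $n\ge2$, $s\in(0,1)$, and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. A set $E$ is *$s$-minimal* in $\Omega$ if it minimizes
$$\operatorname{Per}_s(E,\Omega)=\frac12\iint_{\mathbb R^{2n}\setminus(\Omega^c)^2}\frac{|\chi_E(x)-\chi_E(y)|}{|x-y|^{n+s}}\,dx\,dy$$
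among sets with the same exterior datum $G=E\setminus\Omega$ [CRS]. We write $\operatorname{Sing}E$ for the set of points of $\partial E\cap\Omega$ near which $\partial E$ is not smooth.

Call a datum $G$ **$d$-regular** if it has a unique minimizer $E$ and $\dim_{\mathcal H}\operatorname{Sing}E\le d$. For $d<0$, the last condition means $\operatorname{Sing}E=\emptyset$.

### Previous results

One has $n_s^*\ge2$ for all $s$ [SV], $n_s^*\ge3$ for small $s$ [Ts], and $n_s^*\ge7$ for $s$ near $1$ [CV]. The Simons cone is minimizing for $s$ near $1$ [NP], and in fact for all $s$ [PW]. Thus $n_s^*\le7$, with equality near $s=1$.

The best generic regularity result known to me is due to Dipierro, Fernández-Real and Valdinoci [DFV]. For $\Omega=B_1$, they show that every datum satisfying a Minkowski content condition is an $L^1_{\rm loc}$ limit of $(n-n_s^*-2)$-regular data.

For classical area minimizers, generic smoothness is known in dimension $8$ [HS], in dimensions $9$ and $10$ [CMS], and in dimension $11$ [CMSW].

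### New results

Let $\mu=\mu_s=(1+|x|)^{-n-s}dx$. A family $(G_t)_{t\in[0,1]}$ of measurable subsets of $\Omega^c$ is **admissible** if, for some $c>0$,
$$G_\tau\subset G_t\quad\text{and}\quad\mu(G_t\setminus G_\tau)\ge c(t-\tau)\qquad\text{for all }\tau<t.$$

**Theorem 1.** *For all $n\ge2$ and $s\in(0,1)$ there is $\gamma=\gamma(n,s)>0$ such that, in every admissible family, $G_t$ is $(n-n_s^*-2-\gamma)$-regular for a.e. $t$. In particular, the minimizer is smooth in $\Omega$ for a.e. $t$ if $n\le n_s^*+2$.*

**Theorem 2.** *For every $n\ge8$ there are $s_n<1$ and $\epsilon_n>0$ such that, for $s\in(s_n,1)$ and every admissible family, $G_t$ is $(n-11-\epsilon_n)$-regular for a.e. $t$. In particular, the minimizer is smooth in $\Omega$ for a.e. $t$ if $n\le11$.*

**Corollary 3.** *Let $d$ be the bound in either theorem. For every measurable $G\subset\Omega^c$ and every ball $B\subset\Omega^c$, some $d$-regular datum agrees with $G$ outside $B$. Moreover, the $d$-regular data are residual in the $L^1_{\rm loc}$ topology.*

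The resulting ranges of generic smoothness are as follows.

| | From [DFV] | This paper |
|---|---|---|
| every $s$ | $n\le n_s^*+1$, so $n\le3$ | $n\le n_s^*+2$, so $n\le4$ |
| $s$ near $0$ | $n\le4$ | $n\le5$ |
| $s$ near $1$ | $n\le8$ | $n\le11$ |

For $s$ near $1$, the bound on the singular set drops from $n-9$ to $n-11-\epsilon_n$. The constants $\gamma,s_n,\epsilon_n$ come from compactness arguments and are not explicit.

Theorem 1 rests on the following quantitative strict maximum principle.

**Theorem 4.** *There are $C,\gamma>0$, depending only on $n$ and $s$, with the following property. Let $E,F$ be $s$-minimal in $B_4$, with one contained in the other. Then:*

*(a) $\mu(E\triangle F)\le C\operatorname{dist}(x,\partial F)$ for all $x\in\partial E\cap\overline B_1$.*

*(b) If $0\in\operatorname{Sing}E$, then $\mu(E\triangle F)\le C\operatorname{dist}(0,\partial F)^{1+\gamma}$.*

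### Sources of ideas

The combination of a separation estimate with a covering of the singular set of a whole family comes from [FRS, CMS]. See [FY] for the Alt–Caffarelli problem. The proof of Theorem 4 borrows Caffarelli's variable-radius sup-convolutions and his improvement of monotonicity [Ca].

The dichotomy behind Theorem 2, between faster decay and a smaller effective spine, is that of Chodosh, Mantoulidis, Schulze and Wang [CMSW]. The analysis near cylindrical cones follows ideas of Simon and of Edelen–Székelyhidi [ES]. Theorem 2 does not follow from [CMSW] by continuity, because $s$ is fixed while the data and the scales vary. We prove the required estimates uniformly in $s$.

## 2. Known facts

Sets are identified up to null sets. We write $\overline E$ for the support of $\chi_E\,dx$, and $\partial E=\overline E\cap\overline{E^c}$. Cones have vertex $0$. The *spine* of a cone is the linear space of translations preserving it. Put
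$$H_s[E](x)=\mathrm{p.v.}\int\frac{\chi_{E^c}(y)-\chi_E(y)}{|x-y|^{n+s}}\,dy.$$

**(F1)** [CRS] Minimizers exist and satisfy uniform density estimates, so their boundaries are null in the domain of minimality. They are locally compact in $L^1$, and limits are minimizers. Along convergent sequences, $\overline E$, $\overline{E^c}$ and $\partial E$ converge locally in the Hausdorff sense, and limits of singular points are singular.

**(F2)** [CRS, BFV] A boundary point with a tangent ball on either side is regular. At regular points $H_s[E]=0$.

**(F3)** [CRS] Every blow-up is an $s$-minimal cone. The spine of a singular $s$-minimal cone has dimension at most $n-n_s^*-1$.

**(F4)** [DSV] Nested $s$-minimal sets with a common boundary point in the domain of minimality coincide. Nested nontrivial area-minimizing cones also coincide [Si].

**(F5)** [DFV, Theorem 1.1 and Corollary 2.2] Strictly nested data have nested minimizers. In a strictly increasing family of data, uniqueness fails for at most countably many parameters.

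**(F6)** [ADM, CV]; see also [Xu, §2.2]. The compactness statements in (F1) remain true for $s_i$-minimal sets with $s_i\to1$. The limit is then a classical perimeter minimizer. Near its regular points, the boundaries are smooth graphs converging in $C^1$.

## 3. The separation estimate

In this section $E\subset F$ and $d_F=\operatorname{dist}(\cdot,\overline{F^c})$.

**Lemma 5.** *There are $c_0(n)\in(0,\frac14)$ and $C(n,s)$ with the following property. Let $E\subset F$ be $s$-minimal in $B_{2R}$. Suppose that $0\in\overline E$, that $0<\delta:=d_F(0)\le c_0R$, and that for some $|p|\le c_0/R$,*
$$d_F(z)\ge\delta\psi(z)\quad\text{on }\overline E\cap B_R,\qquad\psi(z):=1+p\cdot z-c_0R^{-2}|z|^2.\tag{1}$$
*Then there is $X\in C_c^\infty(B_R;\mathbb R^n)$, with $|X(0)|=1$ and $|X|+R|DX|+R^2|D^2X|\le C$, such that $\Phi=\mathrm{id}+\delta X$ is a diffeomorphism, $\Phi(E)\subset F$, and*
$$\int_{F\setminus\Phi(E)}\frac{dz}{|z-\Phi(0)|^{n+s}}\le C\delta R^{-1-s}.\tag{2}$$

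*Proof.* By scaling, take $R=1$. Let $y=\delta e$, $|e|=1$, be a nearest point of $\overline{F^c}$ to $0$. Then $B_\delta$ is an interior tangent ball for $F$ at $y$.

By (1), the function $|z-y|-\delta\psi(z)$ is nonnegative on $\overline E\cap B_1$. It vanishes at $0$, where it is smooth with nonzero gradient. Thus $0\in\partial E$, and $E$ has an exterior tangent ball there. By (F2), both points are regular and $H_s[E](0)=H_s[F](y)=0$.

Choose a positive multiple $S=\lambda O$ of a rotation such that $S^Te=e+\delta p$ and $|S-I|\le C_n\delta|p|$. The matrix $T=(S-I)/\delta$ satisfies $T^Te=p$, and $|T|\le\frac12$ if $c_0$ is small. Take $\zeta\in C_c^\infty(B_1;[0,1])$ equal to $1$ near $0$, and set
$$X(z)=\zeta(z)\psi(z)\frac{e+Tz}{|e+Tz|}.$$
Then $\|X\|_{C^2}\le C_n$, so $\Phi$ is a diffeomorphism for small $c_0$. Since $|\Phi(z)-z|\le d_F(z)$ on $\overline E$, we have $\Phi(E)\subset F$. Also $\Phi(0)=y$ and
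$$DX(0)=ep^T+(I-ee^T)T=T.$$
Hence $D\Phi(0)=S$ is conformal.

We have $|D\Phi(z)-S|\le C_n\delta\min(1,|z|)$, and therefore
$$\left|\frac{\det D\Phi(z)}{|\Phi(z)-y|^{n+s}}-\frac{\lambda^{-s}}{|z|^{n+s}}\right|\le C\delta\,\frac{\min(1,|z|)}{|z|^{n+s}}.$$
The right side is integrable because $0<s<1$. The sets $\Phi^{-1}(B_{\lambda r}(y))$ and $B_r$ differ by measure $O(r^{n+1})$, so we may change variables in the principal value. This gives
$$\big|H_s[\Phi(E)](y)-\lambda^{-s}H_s[E](0)\big|\le C\delta.$$
Finally, $H_s[\Phi(E)](y)-H_s[F](y)$ is twice the integral in (2). ∎

**Lemma 6.** *There is $R=R(n,s)\ge1/c_0$ such that, if the hypotheses of Lemma 5 hold with this $R$ and with $\delta\le1/R$, then $E$ has no singular point in $\overline B_1$.*

*Proof.* Otherwise take counterexamples with $R_i\to\infty$. Along a subsequence, $E_i$ converges to a minimizer $E$ with a singular point, and $X_i$ converges in $C^1_{\rm loc}$ to a constant unit vector $e$.

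Fix $0\le\xi\in C_c^\infty(\mathbb R^n)$ and $|v|<1$. By (1), $E_i+\delta_iv\subset F_i$ on the support of $\xi$ for large $i$. By (2),
$$\int_{E_i+\delta_iv}\xi\le\int_{F_i}\xi\le\int_{\Phi_i(E_i)}\xi+o(\delta_i).$$
Subtract $\int_{E_i}\xi$, divide by $\delta_i$, and pass to the limit. We obtain $\int_E(v-e)\cdot\nabla\xi\le0$.

The positive multiples of the vectors $v-e$ fill the halfspace $\{\omega:\omega\cdot e<0\}$. So $\chi_E$ is a monotone function of $x\cdot e$. Thus $E$ is a halfspace or is trivial, a contradiction. ∎

**Proof of Theorem 4.** Passing to complements if necessary, assume $E\subsetneq F$. We may also assume $F\ne\mathbb R^n$. By (F4), $d_F>0$ on $\overline E\cap B_4$. On $\partial E$, the function $d_F$ is the distance to $\partial F$.

(a) We prove that
$$d_F\ge c\,\mu(F\setminus E)\quad\text{on }\overline E\cap\overline B_1.\tag{3}$$
Let $q(x)=4-|x|^2$, and let $x$ attain $\lambda=\min_{\overline E\cap B_2}d_F/q^2$. It suffices to show $\mu(F\setminus E)\le C\lambda$. Since $\mu$ is finite, we may assume $\lambda$ is small. We have
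$$\frac{q(x+z)^2}{q(x)^2}\ge1-\frac{4x\cdot z+2|z|^2}{q(x)}.$$
So Lemma 5 applies at $x$, with $R=c_0q(x)/8$ and $\delta=\lambda q(x)^2$. It gives $\mu(F\setminus\Phi(E))\le C\delta R^{-1-s}\le C\lambda$. A change of variables gives $\mu(\Phi(E))-\mu(E)\le C\delta R^{n-1}\le C\lambda$. Adding these proves (3).

(b) Take $R$ from Lemma 6, and put
$$\gamma=c_0R^{-2},\qquad h=d_F(0),\qquad\ell(x)=(|x|^2+R^2h^2)^{1/2}.$$
Let $x$ minimize $d_F\,\ell^\gamma$ on $\overline E\cap\overline B_1$, and write $\ell=\ell(x)$. Comparison with the origin gives
$$d_F(x)\,\ell^\gamma\le R^\gamma h^{1+\gamma},\qquad d_F(x)\le h\le\ell/R.\tag{4}$$

Suppose $\ell\le1/(R+1)$. Then $B_{R\ell}(x)\subset B_1$. For $|z|<R$ with $x+\ell z\in\overline E$, convexity of $t\mapsto t^{-\gamma/2}$ gives
$$\frac{d_F(x+\ell z)}{d_F(x)}\ge\Big(1+\frac{2x\cdot z}{\ell}+|z|^2\Big)^{-\gamma/2}\ge1-\gamma\frac{x\cdot z}{\ell}-\frac\gamma2|z|^2.$$
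Thus Lemma 6 applies to $(E-x)/\ell$ and $(F-x)/\ell$. But the first set is singular at $-x/\ell\in\overline B_1$, a contradiction.

Hence $\ell>1/(R+1)$, and (b) follows from (3) and (4). ∎

We record a consequence. If $\mathcal C$ is a singular minimizing cone, then
$$\mathcal C\subset\mathcal C+y\quad\Longrightarrow\quad y\in\operatorname{spine}\mathcal C.\tag{5}$$
Indeed, by scaling $\mathcal C\subset\mathcal C+ty$ for all $t>0$. Theorem 4(b) gives $\mu((\mathcal C+ty)\setminus\mathcal C)=o(t)$, so $\partial_y\chi_{\mathcal C}=0$. For classical area-minimizing cones, (5) is proved after Lemma 9.

## 4. Proof of Theorem 1

Fix an admissible family and choose a minimizer $E_t$ for each $t$. By (F5), these sets are nested, and they are unique for all but countably many $t$. By (F4), their boundaries are disjoint in $\Omega$. Put
$$Z=\bigcup_t\operatorname{Sing}E_t.$$
For $x\in Z$, let $u(x)$ be the parameter with $x\in\partial E_{u(x)}$, and write $E^x=E_{u(x)}$.

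Measure the distance between sets by $\int_{E\triangle F}e^{-|x|}dx$. For $0<\eta\le\frac18$, an **$\eta$-cell** is a pair $(A,r)$, with $\emptyset\ne A\subset Z$ and $\operatorname{diam}A\le r$, such that for every $x\in A$:

- $B_{r/\eta}(x)\subset\Omega$;
- for every $r'\in(0,r]$, the set $(E^x-x)/r'$ is within distance $\eta$ of some cone.

By (F3), for each $\eta$ the set $Z$ is covered by countably many $\eta$-cells. If $\emptyset\neq A'\subset A$ and $\operatorname{diam}A'\le r'\le r$, then $(A',r')$ is again an $\eta$-cell. We *normalize* a cell by translating and dilating the whole configuration so that $0\in A$ and $r=1$.

**Lemma 7.** *Let $(A_i,1)$ be normalized $\eta_i$-cells, possibly from different families, with $\eta_i\to0$. Assume that $s_i\equiv s$ or that $s_i\to1$. After passing to a subsequence, there is a singular cone $\mathcal C$, respectively $s$-minimal or area-minimizing, such that for every choice of $x_i\in A_i$,*
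$$E_i^{x_i}\to\mathcal C\qquad\text{and}\qquad\operatorname{dist}(x_i,\operatorname{spine}\mathcal C)\to0.$$

*Proof.* By (F1) or (F6), we may assume that $E_i^0$ converges to a singular minimizing cone $\mathcal C$. Consider any further subsequence along which $x_i\to y$ and $E_i^{x_i}-x_i\to\mathcal C'$. Then $\mathcal C'$ is also a singular minimizing cone, and $\mathcal C$ and $\mathcal C'+y$ are nested. Blowing down shows that $\mathcal C$ and $\mathcal C'$ are nested, so they are equal by (F4). Now (5), applied to $y$ or $-y$, gives $y\in\operatorname{spine}\mathcal C$. ∎

We use the following slicing observation.

**(S)** *Suppose $A\subset Z$ has finite covers by sets $A_j\subset A$, with $\operatorname{diam}A_j\le r_j\le1$, for which $\sum_jr_j^d\operatorname{diam}u(A_j)$ is arbitrarily small. Then, for a.e. $t$, the set $A\cap u^{-1}(t)$ is empty if $d\le0$, and is $\mathcal H^d$-null if $d>0$.*

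For $d\le0$, the covers show that $|u(A)|=0$. For $d>0$, let $I_j$ be the convex hull of $u(A_j)$. Then $\mathcal H^d_\infty(A\cap u^{-1}(t))\le C\sum_jr_j^d\chi_{I_j}(t)$, and the right side has arbitrarily small integral.

**Proof of Theorem 1.** Let $m=n-n_s^*-1$. If $m<0$, then $Z$ is empty. Otherwise, Lemma 7 and (F3) show that for each $\theta\in(0,\frac12)$ there is $\eta>0$ such that every $\eta$-cell $(A,r)$ splits into at most $C_n\theta^{-m}$ cells $(A_j,\theta r)$.

On a fixed cell, admissibility and Theorem 4(b), rescaled, give
$$|u(x)-u(x')|\le C_A|x-x'|^{1+\gamma}.$$
Given $d>m-1-\gamma$, choose $\theta$ with $C_n\theta^{d+1+\gamma-m}\le\frac12$. After $l$ subdivisions, the sum in (S) is $O(2^{-l})$. So the conclusion of (S) holds for every $\eta$-cell, and hence for $Z$.

If $m-1-\gamma<0$, take $d=0$. Otherwise let $d\downarrow m-1-\gamma$ along a sequence. ∎

## 5. Linearization as $s\to1$

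From now on $n\ge8$ and $s\ge\frac34$. For an area-minimizing cone $\mathcal C$, let $\Sigma$ be the regular part of $\partial\mathcal C$. It is connected [BG]. Let $\nu$ be its outer normal and $J=\Delta_\Sigma+|\mathrm{II}|^2$ its Jacobi operator. A *supersolution* is a lower semicontinuous function $w:\Sigma\to[0,\infty]$ with $Jw\le0$ in the viscosity sense.

**Lemma 8.** *Let $s_i\to1$ and $\varepsilon_i>0$. Suppose that, near each point of $\Sigma$, the sets $E_i$ and $F_i$ are subgraphs of smooth functions converging in $C^1$ to the function describing $\mathcal C$, and that $H_{s_i}=0$ on these graphs. For $q\in\partial E_i$, let $\varepsilon_iw_i(q)$ be the signed distance from $q$ to $\partial F_i$, positive inside $F_i$.*

*(a) If $E_i\subset F_i$, then $w(q)=\inf\{\liminf w_i(q_i):\partial E_i\ni q_i\to q\}$ is a supersolution.*

*(b) If the $w_i$ are locally uniformly bounded and $\mu_{s_i}(E_i\triangle F_i)=O(\varepsilon_i)$, then a subsequence converges locally uniformly on $\Sigma$ to a smooth solution of $Jw=0$.*

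*Proof.* **The equation.** After a rigid motion and a dilation, work in the box $U=B_1'\times(-1,1)$, where $B_1'\subset\mathbb R^{n-1}$. Here $E_i,F_i$ are the subgraphs of $f_i,g_i$, with $f_i,g_i\to f$ in $C^1$ and $|f_i|,|g_i|\le\frac12$. Put $V_i=(g_i-f_i)/\varepsilon_i$. Then
$$w_i=(1+o(1))\,V_i\big/\sqrt{1+|\nabla f|^2}.$$

Integrate the two curvature equations in the vertical variable and subtract. For $x\in B'_{1/2}$ this gives
$$L_iV_i(x):=(1-s_i)\,\mathrm{p.v.}\!\int_{B_1'}\frac{V_i(x)-V_i(y)}{|x-y|^{n+s_i}}\,a_i(x,y)\,dy=(1-s_i)\big(T_i(x)+O(|V_i(x)|)\big),\tag{6}$$
where, with $f_{i,\tau}=f_i+\tau(g_i-f_i)$,
$$a_i(x,y)=\int_0^1\Big(1+\frac{|f_{i,\tau}(x)-f_{i,\tau}(y)|^2}{|x-y|^2}\Big)^{-\frac{n+s_i}2}d\tau,\qquad T_i(x)=\frac1{\varepsilon_i}\int_{U^c}\frac{(\chi_{F_i}-\chi_{E_i})(Y)}{|(x,g_i(x))-Y|^{n+s_i}}\,dY.$$
The term $O(|V_i|)$ comes from moving the pole from $(x,f_i(x))$ to $(x,g_i(x))$ in the integrals over $U^c$. In case (a), $T_i\ge0$. In case (b), $T_i=O(1)$.

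The kernels $a_i$ are symmetric and lie between two positive constants. The operators have order $1+s_i$ in dimension $n-1>2$. By [Co, Theorems 2.3 and 2.4], functions bounded in $L^2(B_1')$, whose images under $L_i$ are bounded in $L^\infty(B'_{1/2})$, satisfy interior Hölder estimates uniformly in $i$. To apply that result, extend the functions by $0$ and the kernels by $1$. This only adds a bounded zeroth-order coefficient.

**The limit operator.** The $a_i$ converge uniformly to
$$a(x,y)=\big(1+|f(x)-f(y)|^2/|x-y|^2\big)^{-(n+1)/2}.$$
Let $L_i'$ be $L_i$ with $a_i$ replaced by $a$. Since $f$ is smooth, Taylor expansion in polar coordinates shows that, for smooth $\varphi$, uniformly on $B'_{1/2}$,
$$L_i'\varphi\to L\varphi:=-\tfrac12\operatorname{div}(\mathsf A\nabla\varphi),\qquad\mathsf A=\int_{S^{n-2}}\frac{\omega\otimes\omega\,d\omega}{(1+(\omega\cdot\nabla f)^2)^{(n+1)/2}}.$$
Put $\mathsf g=I+\nabla f\otimes\nabla f$. Computing $\int x\otimes x\,e^{-x\cdot\mathsf gx}dx$ in polar coordinates gives $\mathsf A=c_n(\det\mathsf g)^{-1/2}\mathsf g^{-1}$. So $-L$ is a positive multiple of the linearized minimal surface operator, which is $\varphi\mapsto J(\varphi/\sqrt{1+|\nabla f|^2})$.

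**Passage to the limit.** We use perturbed test functions, in the manner of Evans. Given a smooth $\varphi$, let $\varphi_i$ be the weak solution of $L_i\varphi_i=L_i'\varphi$ in $B'_{1/2}$ with $\varphi_i=\varphi$ outside. Testing with $\varphi_i-\varphi$ bounds the energy of this difference by $C\|a_i-a\|_\infty^2$. The fractional Poincaré inequality is uniform with our normalization, so $\varphi_i\to\varphi$ in $L^2$. By the Hölder estimates, the convergence is locally uniform in $B'_{1/2}$.

In case (a), let $V$ be the lower limit of the $V_i$, defined as for $w$. Suppose $V-\varphi$ has a strict local minimum $0$ at $x_0\in B'_{1/2}$, with $L\varphi(x_0)<0$. Put $W_i=V_i-\varphi_i$. There are a small ball $B$ centered at $x_0$ and $\kappa>0$ such that, along a subsequence, $W_i>\kappa$ on $\overline B\setminus\frac12B$ and $\min_BW_i<\kappa$.

Let $\xi_i=(\kappa-W_i)_+\chi_B$. On its support $V_i$ is uniformly bounded, so (6) gives
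$$\langle L_iW_i,\xi_i\rangle\ge c\int\xi_i>0.$$
On the other hand, the contribution of $B\times B$ to this pairing is nonpositive. The remaining contribution is at most $C(1-s_i)\int\xi_i$, because $\xi_i$ is supported in $\frac12\overline B$ and $(W_i)_-$ is bounded in $L^1$. This contradiction proves (a).

In case (b), the Hölder estimates give a locally uniform subsequential limit of $V_i$. The same argument applies to $V_i$ and to $-V_i$. So the limit is a viscosity solution of $LV=0$, and hence is smooth. ∎

We need two classical facts.

First, the area-minimizing cones in $\mathbb R^8$ over products of two spheres are, up to orthogonal maps,
$$Q^l=\{(z',z'')\in\mathbb R^{l+1}\times\mathbb R^{7-l}:|z''|<\alpha_l|z'|\},\qquad\alpha_l^2=\frac{6-l}l,\quad l\in\{2,3,4\}.$$
They are strictly minimizing. Consequently, each side is foliated by the dilates of a smooth connected minimal hypersurface whose distance from $\partial Q^l$ is comparable to $|z|^{-2}$. See [HS] and the appendix on quadratic cones in [CMSW]. We call an orthogonal image of $Q^l\times\mathbb R^{n-8}$ a **critical cylinder**.

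Second, let $\Gamma$ be the regular part of the link of a nonflat area-minimizing cone in $\mathbb R^N$. The top of the Dirichlet spectrum of $\Delta_\Gamma+|\mathrm{II}|^2$ is at least $N-2$, with equality only for products of two spheres. This is due to Simons, Wu and Perdomo for smooth links, and to Zhu [Zh] in general. By stability it is at most $(N-3)^2/4$.

**Lemma 9.** *Let $\mathcal C$ be a singular area-minimizing cone with $k$-dimensional spine, and put $N=n-k\ge8$. There is $b>0$ with the following property. For every nonempty open $O\subset\Sigma$ and compact $K\subset\Sigma$ there is $c>0$ such that every supersolution with $w\ge1$ on $O$ satisfies*
$$w\ge c\,\theta^{-b}\quad\text{on }\theta K,\qquad0<\theta\le1.$$
*If $\mathcal C$ is a critical cylinder, any $b\in(0,2)$ is allowed. Otherwise one can take $b>10-N$.*

*Proof.* Supersolutions are superharmonic, and $\Sigma$ is connected. Hence
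$$\inf_Kw\ge c(O,K)\inf_Ow\quad\text{for all such }O,K.\tag{7}$$

Write $\mathcal C=\mathcal C_0\times\mathbb R^k$, with coordinates $(z,y)$ and $r=|z|$. Take a smooth domain compactly contained in the regular link $\Gamma$ of $\mathcal C_0$. If $N=8$, the link is smooth and we take all of it. Let $0\le\psi\le1$ be its first Dirichlet eigenfunction, with $(\Delta_\Gamma+|\mathrm{II}|^2)\psi=\Lambda\psi$. Then
$$J(r^{-\beta}\psi)=q(\beta)r^{-\beta-2}\psi,\qquad q(\beta)=\beta^2-(N-3)\beta+\Lambda.$$
For $\beta_0=(N-3)/2$ we have $q(\beta_0)\le0$. We choose $b<\beta_0$ with $q(b)>0$ as follows.

- If $N\ge9$, a large domain gives $q(1)>0$, so some $b>1$ works.
- If $N=8$ and $\mathcal C$ is not critical, then $\Lambda>6$, so some $b>2$ works.
- If $\mathcal C$ is critical, then $q(\beta)=(\beta-2)(\beta-3)$, so every $b<2$ works.

Let $0\le\xi(y)\le1$ be the first Dirichlet eigenfunction of a ball about $0\in\mathbb R^k$, so large that the eigenvalue is less than $q(b)$. If $k=0$, take $\xi=1$. For $\tau>0$ put
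$$v=\psi\,(r^{-b}\xi-\tau r^{-\beta_0}).$$
The set $\{v>0,\ r\le1\}$ is relatively compact in $\Sigma$, and $Jv>0$ there. So the infimum of $w/v$ on this set, if finite, is attained on $\{r=1\}$. By (7), it is bounded below independently of $\tau$ and $w$.

Letting $\tau\to0$ gives $w\ge c\psi\xi r^{-b}$ for $r\le1$. Now apply (7) to $\theta^bw(\theta\,\cdot)$. ∎

In particular, a bounded nonnegative Jacobi field vanishes. If $\mathcal C\subset\mathcal C+y$, this applies to $y\cdot\nu$, which proves (5) for area-minimizing cones.

## 6. Minimizers near a critical cylinder

Fix $l\in\{2,3,4\}$ and put $k=n-8$. Write $x=(z,y)\in\mathbb R^8\times\mathbb R^k$ and $r=|z|$. Let $\mathbf Q=Q^l\times\mathbb R^k$, with regular boundary $\Sigma$.

For $s$ near $1$, we can change the aperture $\alpha_l$ to obtain a cylinder $\mathbf Q_s$ with $H_s[\mathbf Q_s]=0$ away from the spine, and with aperture tending to $\alpha_l$ as $s\to1$. These are the cones of [DPW]. Indeed, $H_s$ is constant on the link by symmetry and is continuous in the aperture. Also $(1-s)H_s$ tends to a positive multiple of the classical mean curvature, which changes sign at $\alpha_l$. We do not need $\mathbf Q_s$ to be minimizing.

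Let $h=\operatorname{dist}(\cdot,\partial\mathbf Q_s)\le r$, and define
$$\mathbf e(E,R)=R^{-7/2}\operatorname*{ess\,sup}_{(E\triangle\mathbf Q_s)\cap B_R}r^{5/2}h\ \le1,\qquad\mathbf e^*(E)=\sup_{R\ge1}R^{-1/4}\mathbf e(E,R).$$
For classical limits we use the same notation with $\mathbf Q$. For functions on $\Sigma$, put $\|w\|_R=R^{-7/2}\sup_{\Sigma\cap B_R}r^{5/2}|w|$.

Summing over dyadic ranges of $r$ gives $|(E\triangle\mathbf Q_s)\cap B_R|\le CR^n\mathbf e(E,R)$. Since $s\ge\frac34$, it follows that
$$\mu_s(E\triangle\mathbf Q_s)\le C\mathbf e^*(E).\tag{8}$$
The function $r^{5/2}h$ is $CR^{5/2}$-Lipschitz on $B_R$. From this and the definitions, for orthogonal $O$ and $0<\theta<1$,
$$\mathbf e^*(OE)\le\mathbf e^*(E)+C|O-I|,\qquad\mathbf e^*(E/\theta)\le\max\{\theta^{-7/2}\mathbf e(E,1),\ \theta^{1/4}\mathbf e^*(E)\}.\tag{9}$$

The next lemma is a case of Simon's description of Jacobi fields on cylinders; see [CMSW]. We include a proof.

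**Lemma 10.** *If $Jw=0$ on $\Sigma$ and $\|w\|_R\le CR^{1/4}$ for $R\ge1$, then*
$$w=w_P+(\zeta+\mathsf Sx)\cdot\nu,\qquad w_P:=r^{-2}P(y)-\tfrac16\Delta P(y),$$
*where $P$ is a polynomial of degree at most $3$, $\zeta\in\mathbb R^8$, and $\mathsf S$ is skew-symmetric. In particular, $w$ is a sum of homogeneous fields $w^{(j)}$ of degrees $j=-2,-1,0,1$, and*
$$\|w\|_R\asymp\sum_jR^{j-1}\|w^{(j)}\|_1\qquad\text{for all }R>0.\tag{10}$$

*Proof.* The link is $S^l(\sqrt{l/6})\times S^{6-l}(\sqrt{(6-l)/6})$, and $|\mathrm{II}|^2=6/r^2$. The first eigenvalues of the link's Laplacian are $\sigma=0,6,12$. The eigenfunctions are, respectively, the constants, the components of $\nu$, and the normal components of rotations of $\mathbb R^8$. All other eigenvalues are at least $15$.

The coefficient $v(r,y)$ of $w$ along an eigenfunction satisfies
$$\mathcal Lv:=v_{rr}+\frac6rv_r+\Delta_yv+\frac{6-\sigma}{r^2}v=0,\qquad|v|\le Cr^{-5/2}(1+|x|)^{15/4}.$$

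Suppose $\sigma\ge15$, and put $\Xi=r^{-11/4}(1+|x|^{11/4+4/3})+Mr^{4/3}$. Both $r^{-11/4}$ and $r^{4/3}$ are strict supersolutions of $\mathcal L$. So is $r^{-11/4}|x|^{11/4+4/3}$ in a region $\{r\le c|x|\}$. By homogeneity, $\mathcal L\Xi<0$ everywhere if $M$ is large. Moreover,
$$|v|/\Xi\le Cr^{1/4}(1+|x|)^{-1/3},$$
which tends to $0$ as $r\to0$ or $|x|\to\infty$. The maximum principle gives $v=0$.

For $\sigma=0,6,12$, put $\beta=-2,0,1$ respectively, and $m=7+2\beta$. Then $r^{-\beta}v$ is harmonic on $(\mathbb R^m\setminus\{0\})\times\mathbb R^k$, viewed as a function radial in the first factor. It is locally $O(r^{-(m-2)/2})$, so the singularity is removable. The mean of its absolute value over $B_R$ is $O(R^{5/4-\beta})$, so it is a polynomial in $(r^2,y)$ of degree at most $1-\beta$ in $x$. These three cases give the stated form.

Finally, (10) follows from scaling and the equivalence of norms in finite dimensions. ∎

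**Lemma 11.** *Let $s_i\to1$, and let $E_i$ be $s_i$-minimal in $B_{R_i}$ with $R_i\to\infty$. Suppose $\mathbf e^*(E_i)=O(\varepsilon_i)$, where $0<\varepsilon_i\to0$. Along a subsequence:*

*(a) The heights of $\partial E_i$ over $\partial\mathbf Q_{s_i}$, divided by $\varepsilon_i$, converge locally uniformly on $\Sigma$ to a field $w$ as in Lemma 10.*

*(b) $\mathbf e(E_i,R)/\varepsilon_i\to\|w\|_R$ for every $R>0$.*

*(c) If $E_i/t$ is within distance $\eta_i\to0$ of a cone for every $t\in(0,1]$, then $w$ is homogeneous of degree $1$.*

*Proof.* Part (a) follows from (8), (F6) and Lemma 8(b).

**(b)** Let $K_i=\overline{E_i\triangle\mathbf Q_{s_i}}$. It suffices to prove, for each $R\ge1$, that
$$r^{9/4}h\le C_R\,\varepsilon_i\quad\text{on }K_i\cap B_R\text{ for large }i.\tag{11}$$
Indeed, the region $\{r\le\tau\}$ then contributes $O(\tau^{1/4})$ to both sides of (b), and (a) handles the region $\{r\ge\tau\}$.

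Suppose (11) fails. Let $x_i=(z_i,y_i)$ maximize $(2R-|x|)^{1/4}r^{9/4}h$ on $K_i\cap\overline B_{2R}$. Along a subsequence, the maximum is $M_i\varepsilon_i$ with $M_i\to\infty$. Put
$$\ell_i=2R-|x_i|,\qquad\rho_i=|z_i|,\qquad\lambda_i=h(x_i)/\rho_i\le1,\qquad\widetilde E_i=\big(E_i-(0,y_i)\big)/\rho_i.$$
Since $r^{5/2}h\le C\varepsilon_i$ at $x_i$, we have $M_i\le C(\ell_i/\rho_i)^{1/4}$. Thus $\ell_i/\rho_i\to\infty$.

By maximality, on the rescaled set $\widetilde K_i$ we have $r^{9/4}h\le2\lambda_i$ in the ball of radius $\ell_i/(4\rho_i)$, and
$$r^{9/4}h\le(1+o(1))\lambda_i\quad\text{on bounded sets}.\tag{12}$$
Also $h=\lambda_i$ at a point of $\widetilde K_i$ with $r=1$ and $y=0$.

We check that $\mathbf e^*(\widetilde E_i)=O(\lambda_i)$. For $1\le T\le\ell_i/(4\rho_i)$, we have $\mathbf e(\widetilde E_i,T)\le2\lambda_i$. For larger $T$,
$$\mathbf e(\widetilde E_i,T)\le C(T\rho_i)^{-7/2}(T\rho_i+2R)^{15/4}\varepsilon_i\le C\ell_i^{-7/2}T^{1/4}\varepsilon_i\le C\lambda_iT^{1/4}.$$
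The last step uses $\lambda_i=M_i\varepsilon_i\ell_i^{-1/4}\rho_i^{-13/4}$. Passing to a subsequence, there are two cases.

*Suppose $\lambda_i\to0$.* Part (a) and (12) give a Jacobi field with $|\widetilde w|\le r^{-9/4}$, with equality at some point. But $Jr^{-9/4}<0$, which contradicts the maximum principle.

*Suppose $\lambda_i\to\lambda>0$.* By (F6), we obtain an entire classical minimizer $E\ne\mathbf Q$ with $r^{9/4}h\le\lambda$ on $\overline{E\triangle\mathbf Q}$. Say $E\not\subset\mathbf Q$; the other case is symmetric.

Outside $\overline{\mathbf Q}$, let $\Theta(z)$ be the $1$-homogeneous function equal to $1$ on a Hardt–Simon leaf. Then $\Theta^3\asymp r^2h$, so
$$\Theta^3\le C\min(r^3,r^{-1/4})\quad\text{on }\overline E\setminus\overline{\mathbf Q}.\tag{13}$$
Thus the supremum $a$ of $\Theta$ on this set is positive and finite, and it is approached with $z$ bounded. After translating in $y$ and taking a limit of minimizers, we may assume it is attained.

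Every contact point with the smooth minimal hypersurface $\{\Theta=a\}$ is regular for $E$. By the strong maximum principle, $\partial E$ contains this whole hypersurface. Since $r$ is unbounded on it, this contradicts (13). So (11) holds.

**(c)** Let $N_i=\sup_{0<t\le1}t^{1/2}\mathbf e(E_i,t)$. If $N_i=O(\varepsilon_i)$ along a subsequence, then (b) gives $\|w\|_t\le Ct^{-1/2}$ for $t\le1$. By (10), $w=w^{(1)}$.

Otherwise $N_i/\varepsilon_i\to\infty$. Choose $t_i$ so that $\lambda_i=\mathbf e(E_i,t_i)$ satisfies $t_i^{1/2}\lambda_i\ge N_i/2$. Since $\mathbf e(E_i,t)\le Ct^{-7/2}\varepsilon_i$ for $t\le1$, we have $t_i\to0$. The sets $\widetilde E_i=E_i/t_i$ satisfy
$$\mathbf e(\widetilde E_i,1)=\lambda_i,\qquad\mathbf e(\widetilde E_i,R)\le2\lambda_iR^{-1/2}\quad\text{for }0<R\le1/t_i.$$
For $R\ge1/t_i$, we have $\mathbf e(\widetilde E_i,R)\le C\varepsilon_iR^{1/4}$. Hence $\mathbf e^*(\widetilde E_i)=O(\lambda_i)$.

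If $\lambda_i\to0$, parts (a) and (b) give a field with $\|\widetilde w\|_1=1$ and $\|\widetilde w\|_R\le2R^{-1/2}$ for all $R>0$. This contradicts (10).

If instead $\lambda_i\to\lambda>0$ along a subsequence, then $\widetilde E_i$ subconverges to a cone $\mathcal C$ with $\mathbf e(\mathcal C,R)\le2R^{-1/2}$. The left side is independent of $R$, so $\mathcal C=\mathbf Q$. Hausdorff convergence then gives $\lambda_i\to0$, again a contradiction. ∎

## 7. Proof of Theorem 2

By compactness, there is $\rho=\rho(n)\in(0,\frac18)$ such that every singular area-minimizing cone has a boundary point $p_0\in B_{1/2}$ for which $\overline B_{2\rho}(p_0)$ contains no singular point.

For $x,x'\in Z$ with $u(x)\ne u(x')$, define the gap at scale $t$ by
$$g(x,x',t)=\frac1t\ \sup_{p\in\partial E^x\cap B_t(x)}\ \inf_{q\in\partial E^x\cap B_{\rho t}(p)}\operatorname{dist}(q,\partial E^{x'}).$$
For $A\subset Z$, put
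$$M(A,t)=\sup_{\substack{x,x'\in A\\u(x)\ne u(x')}}\frac{|u(x)-u(x')|}{g(x,x',t)},$$
with $M=0$ if $u$ is constant on $A$. With $\pi(z,y)=z$, put
$$D(A,t)=\inf_{l,\ O\in O(n)}\ \sup_{x,x'\in A}\left[\mathbf e^*\Big(\frac{O(E^x-x)}t\Big)+\frac{|\pi O(x-x')|}t\right].$$
Both quantities are monotone in $A$. Finally, define
$$\Psi(A,t)=M(A,t)\,D(A,t)^{1/7}.$$

If $(A,t)$ is a cell, then $g\le2$ and $D\le2$, and $M<\infty$ by Theorem 4(a). We also have
$$g(x,x',t)\le CD(A,t),\qquad\text{and hence}\qquad\operatorname{diam}u(A)\le C\Psi(A,t).\tag{14}$$

To prove the first inequality, take $x=0$ and $t=1$. We may assume $D$ is small. Rotate so that the supremum defining $D$ is less than a small number $D'>D$. Every $p\in\partial E^0\cap B_1$ then has $h(p)\le(D')^{2/7}$. So $B_{\rho/2}(p)$ contains a point $q_0\in\partial\mathbf Q_s$ with $r\ge\rho/8$. In $B_{\rho/16}(q_0)$, both $E^0$ and $E^{x'}$ agree with $\mathbf Q_s$ outside $\{h\le CD'\}$. Both boundaries therefore pass within $CD'$ of $q_0$. Let $D'\downarrow D$.

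**Proposition 12.** *There is $\eta=\eta(n)>0$ with the following property. If $s>1-\eta$, then every $\eta$-cell $(A,t)$ has a finite partition into cells $(A_j,\theta t)$, for some $\theta\in[\eta,\frac12]$, such that*
$$\theta^{n-11}\sum_j\Psi(A_j,\theta t)\le\tfrac14\Psi(A,t).\tag{15}$$

*Proof.* Otherwise there are normalized counterexamples $(A_i,1)$ with $\eta_i\to0$ and $s_i\to1$. The function $u$ is not constant on $A_i$, since then (15) would be trivial. So $M(A_i,1)>0$, and $D(A_i,1)>0$ by (14).

Let $\mathcal C$ be the cone from Lemma 7. Let $k$ be the dimension of its spine and $N=n-k$. Take $b$ from Lemma 9. We will find a fixed $\theta$ for which (15) holds for large $i$ along a subsequence. Constants below are independent of $\theta$ and $i$.

**Step 1: decay of $M$.** We claim that, for each fixed $\theta\in(0,\frac12)$ and all large $i$,
$$M(A_i,\theta)\le C\theta^{1+b}M(A_i,1).\tag{16}$$

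Take any $x_i,x_i'\in A_i$ with $u(x_i)\ne u(x_i')$. The nested sets $E_i^{x_i}-x_i$ and $E_i^{x_i'}-x_i$ both converge to $\mathcal C$. After passing to a subsequence, and to complements if needed, apply Lemma 8(a) with $\varepsilon_i=g(x_i,x_i',1)/2$. We get a supersolution with $w\ge1$ on $\Sigma\cap B_\rho(p)$, for some $p\in\partial\mathcal C\cap\overline B_1$.

Every such set contains a member of a fixed finite family of nonempty open subsets of $\Sigma$. So Lemma 9 gives
$$w\ge c\,\theta^{-b}\quad\text{on }\theta\big(\partial\mathcal C\cap\overline B_{2\rho}(p_0)\big),$$
with $c$ independent of the chosen pairs. In the definition of $g$, use boundary points converging to $\theta p_0$. This gives
$$g(x_i,x_i',\theta)\ge\tfrac c4\,\theta^{-1-b}g(x_i,x_i',1)$$
for large $i$. Since the pairs were arbitrary, (16) follows.

**Step 2: $\mathcal C$ is not a critical cylinder.** By (8), $D(A_i,1)$ is bounded away from $0$. By Lemma 7, for large $i$ the set $A_i$ splits into at most $C\theta^{-k}$ cells at scale $\theta$. Each has $D\le2$. By (16), the left side of (15) is at most
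$$C\theta^{n-11-k+1+b}\,\Psi(A_i,1)=C\theta^{N-10+b}\,\Psi(A_i,1).$$
The exponent is positive by Lemma 9, so (15) holds for small $\theta$.

**Step 3: $\mathcal C$ is a critical cylinder.** Now $k=n-8$, and we take $b=2-\frac1{56}$. Lemma 7, Hausdorff convergence and the bound $\mathbf e\le1$ show that $\varepsilon_i:=D(A_i,1)\to0$. After applying orthogonal maps and passing to a subsequence, $l$ is fixed and
$$\mathbf e^*(E_i^x-x)+|\pi x|\le C\varepsilon_i\quad\text{for all }x\in A_i.\tag{17}$$

Lemma 11, applied to $E_i^0$, gives a field $w_P+\mathsf Sx\cdot\nu$, where $P$ is a homogeneous cubic or zero. Rotate the configurations by $\exp(-\varepsilon_i\mathsf S)$. By (9), the bound (17) persists with a larger constant. The limit field of $E_i^0$ is now $w_P$.

Take any $x_i=(z_i,y_i)\in A_i$. Along a subsequence, $y_i\to\bar y$ and $z_i/\varepsilon_i\to\zeta$. Lemma 11, applied to $E_i^{x_i}-x_i$, gives a homogeneous field $w'=w_{P'}+\mathsf S'x\cdot\nu$ of degree $1$. We claim that
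$$\partial_{\bar y}P\equiv0,\qquad w'=w_P,\qquad\zeta=0.\tag{18}$$

Since $E_i^{x_i}$ and $E_i^0$ are nested, the field
$$W(z,y)=w'(z,y-\bar y)+\zeta\cdot\nu-w_P(z,y)$$
has one sign. Its average over the link, at fixed $(r,y)$, is $w_{\widetilde P}$, where $\widetilde P=P'(\cdot-\bar y)-P$. So $r^2w_{\widetilde P}$ is a harmonic polynomial on $\mathbb R^3\times\mathbb R^k$ of one sign, and must be constant. Thus $\widetilde P$ is constant.

Comparing cubic terms gives $P'=P$. Comparing quadratic terms then gives $\partial_{\bar y}P=0$, so $\widetilde P=0$. Now $W$ has one sign and zero averages, so $W=0$. Its part of degree $1$ is $\mathsf S'x\cdot\nu$, which therefore vanishes. Hence $w'=w_P$ and $\zeta\cdot\nu\equiv0$. This proves (18).

*Suppose $P\ne0$.* By (18), the sets $A_i$ accumulate on the subspace $\{0\}\times\{\bar y:\partial_{\bar y}P\equiv0\}$, which has dimension at most $k-1$. So, for large $i$, the set $A_i$ splits into at most $C\theta^{1-k}$ cells at scale $\theta$. By (9) and (17), $D(A_i,\theta)\le C\theta^{-7/2}\varepsilon_i$. The left side of (15) is at most
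$$C\theta^{n-11}\theta^{1-k}\theta^{1+b}\theta^{-1/2}\,\Psi(A_i,1)=C\theta^{\frac12-\frac1{56}}\,\Psi(A_i,1).$$

*Suppose $P=0$.* The points $x_i$ were arbitrary, so (18) and Lemma 11(b) give
$$\sup_{x\in A_i}\big[\mathbf e(E_i^x-x,1)+|\pi x|\big]=o(\varepsilon_i).$$
By (9), $D(A_i,\theta)\le C\theta^{1/4}\varepsilon_i$ for large $i$. Split $A_i$ into at most $C\theta^{-k}$ cells at scale $\theta$. The left side of (15) is at most
$$C\theta^{n-11}\theta^{-k}\theta^{1+b}\theta^{1/28}\,\Psi(A_i,1)=C\theta^{1/56}\,\Psi(A_i,1).$$

In every case, (15) holds for a small fixed $\theta$ and large $i$. Since eventually $\theta\ge\eta_i$, this is a contradiction. ∎

**Proof of Theorem 2.** Take $\eta$ from Proposition 12. Set $s_n=1-\eta$, and define $\epsilon_n>0$ by $\eta^{-\epsilon_n}=2$. With $d=n-11-\epsilon_n$, inequality (15) gives
$$\sum_j(\theta t)^d\,\Psi(A_j,\theta t)\le\tfrac12\,t^d\,\Psi(A,t).$$
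Iterate this, starting from any $\eta$-cell. The scales tend to $0$, and by (14) so do the sums in (S). Thus the conclusion of (S) holds for each $\eta$-cell, and hence for $Z$. Uniqueness for a.e. parameter is (F5). ∎

## 8. Proof of Corollary 3

Given $G$ and $B$, let $B^t$ be the ball concentric with $B$ with $\mu(B^t)=t\mu(B)$. The family $G_t=(G\setminus B)\cup B^t$ is admissible, which proves the first assertion. Since $B$ can be arbitrarily small, the $d$-regular data are dense.

The space of data is complete for the metric $\mu(G\triangle G')$, which induces the $L^1_{\rm loc}$ topology. Suppose $G_i\to G$. For every $A\subset\Omega$, the energies of $A\cup G_i$ and $A\cup G$ differ by at most
$$\int_\Omega\int_{G_i\triangle G}|x-y|^{-n-s}\,dy\,dx.$$
This tends to $0$, because the kernel is integrable on $\Omega\times\Omega^c$. By compactness and lower semicontinuity, minimizers for $G_i$ therefore subconverge to minimizers for $G$.

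Fix a compact set $K\subset\Omega$, an integer $j\ge1$, and a number $d'\ge0$ with $d'>d$. Consider the set of data such that:

- every minimizer satisfies $\mathcal H^{d'}_\infty(K\cap\operatorname{Sing}E)<1/j$;
- any two minimizers differ by a set of measure less than $1/j$.

This set is open, by the preceding compactness, (F1), and the upper semicontinuity of Hausdorff content on compact sets. It contains the $d$-regular data, so it is dense.

Intersect these sets over all $j$, over a compact exhaustion of $\Omega$, and over a sequence $d'\downarrow d$. If $d<0$, use $d'=0$ instead. The intersection is residual and consists of $d$-regular data. ∎
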